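\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Sh}{{\mathsf S}}
\newcommand{\ol}{\overline}
\newcommand{\dist}{\operatorname{dist}}

\title{A critical exponent for the Lane--Emden equation\\ in half--spaces and cone--like domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider positive solutions of $-\Delta u=u^p$ in a half--space of $\R^N$ which vanish on the
boundary. It has been conjectured that there are none for any $p>1$. We prove that there is a number
$p_0>1$, independent of $N$, such that for $1<p<p_0$ a solution exists if and only if $(N-2)p>N+2$.
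In every large dimension the conjecture therefore fails on the whole interval $\frac{N+2}{N-2}<p<p_0$.
Solutions are also constructed in a wide class of cone--like domains.
\end{abstract}

\section{Introduction}

This paper is concerned with the solvability of the Dirichlet problem
\begin{equation}\label{*}
-\Delta u=u^p,\quad u>0\quad\mbox{in }\:G,\qquad u=0\quad\mbox{on }\:\partial G.
\end{equation}
Here $p\in\R$ and $G\subseteq\R^N$ ($N\ge2$) is an unbounded domain, the main example being
the half--space $\R^N_+=\{x_N>0\}$. By a {\em solution} we mean a function $u\in C^2(G)\cap C(\ol G)$.
Nothing is assumed about its behaviour at infinity.

For {\em supersolutions} in cone--like domains the critical exponents are known. The case $p>1$ is due to
Bandle and Levine \cite{BL}, Bandle and Ess\'en \cite{BE} and Berestycki, Capuzzo--Dolcetta and
Nirenberg \cite{BCN}, and the case $p<1$ to Kondratiev, Liskevich, Moroz and Sobol \cite{KLMS}.
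In a half--space, positive supersolutions fail to exist near infinity exactly when
$-1\le p\le\frac{N+1}{N-1}$.

For {\em solutions} of (\ref{*}) the answer is not known even in $\R^N_+$. Gidas and Spruck \cite{GS}
proved that there are none if $p>1$ and $(N-2)p\le N+2$. For larger $p$, bounded solutions were excluded by
Dancer \cite{D1} and Farina \cite{F} in increasing ranges of $p$, and by Chen, Lin and Zou \cite{CLZ} for all $p>1$.
Dupaigne, Sirakov and Souplet \cite{DSS} excluded solutions which are monotone in $x_N$ or bounded on strips.
Dupaigne, Farina and Petitt \cite{DFP} excluded those which are stable outside a compact set.
The conjecture, stated for instance in \cite{DFP}, is that no solution exists for any $p>1$.
See \cite{LS,QWW} for recent progress on half--space problems.

We show that the conjecture is false, and we settle the existence question, in all dimensions at once,
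for every exponent below a fixed number $p_0>1$.

\begin{theorem}\label{Main}
There is $p_0>1$ such that the following holds for all $N\ge2$ and $-\infty<p<p_0$.
Problem (\ref{*}) has a solution in $\R^N_+$ if and only if $p<-1$ or $(N-2)p>N+2$.
\end{theorem}

\begin{remark}
$(i)$ The new assertion is existence for $\frac{N+2}{N-2}<p<p_0$. In particular, for each $p\in(1,p_0)$
the Liouville theorem holds precisely in the dimensions $N\le\frac{2(p+1)}{p-1}$.

$(ii)$ By \cite{DSS,DFP}, the solutions obtained for $p>1$ are unbounded on a strip, are not monotone in $x_N$,
and are not stable outside any compact set. So the extra hypotheses in those papers cannot be dropped.

$(iii)$ We do not compute $p_0$, and the proof says nothing about supercritical exponents $p\ge p_0$.
\end{remark}

The existence part is a special case of a result which uses very little about the domain.

\begin{theorem}\label{Cone}
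There is $N_0$ with the following property. Let $N\ge N_0$ and $\frac{N+2}{N-2}<p\le\frac{N+1}{N-3}$.
Let $G\subseteq\R^N$ be a domain which is regular for the Dirichlet problem and contains
all points within some fixed positive distance of a four--dimensional affine subspace.
Then (\ref{*}) has a solution.
\end{theorem}

\begin{remark}
Theorem \ref{Cone} covers every regular cone or cone--like domain containing a half--space, and the convex cones
$\{x_1>0,\dots,x_l>0\}$ with $l\le N-4$. Circular cones narrower than a half--space carry no solution \cite{Bu}.
Thus, for these $N$ and $p$, a circular cone carries a solution if and only if it contains a half--space.
\end{remark}

Our solutions concentrate along infinitely many circles. Near each circle they resemble a {\em filament},
an entire solution which is periodic in one variable and decays fast in the others.
A thin filament can be held in place by adding to the equation a small positive source which is spread along
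straight lines far from the origin. This source is in turn imitated by a dense bundle of much thinner filaments,
which are held by sources still farther away. In the limit all sources are pushed to infinity.
The main difficulty is to reach {\em every} exponent, since filaments are then not explicit and may be degenerate.
We bound their Morse index independently of the dimension, and we show that this bound alone limits
the loss in the linear theory to a fixed power.

Several ingredients come from earlier work. The bifurcation of periodic solutions from a ground state is Dancer's
idea \cite{D2} (see \cite{Lu} for a variational approach), and we continue the branch as in \cite{R}.
Solutions concentrating along a curve, for $p$ close to $\frac{N+1}{N-3}$, were built by del Pino, Musso and Pacard \cite{DMP}.
Lemma \ref{L-Jordan} adapts Pontryagin's bound \cite{P} on Jordan chains, and Lemma \ref{L-linear}
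uses standard Floquet theory \cite{K}. Replacing a continuous term by many small objects is familiar from
homogenization \cite{CM}. The large--dimension rescaling in Lemma \ref{L-shape} has an analogue in the theory of
black strings \cite{E}.

The rest of the paper contains the proofs.

\section{Proof of Theorems \ref{Main} and \ref{Cone}}

\paragraph{Nonexistence.}
For $-1\le p<1$ there is no positive supersolution in $\R^N_+$, by \cite[Theorem 1]{KLMS}.
For $p=1$ there is none because $\R^N_+$ contains arbitrarily large balls.
The case $p>1$, $(N-2)p\le N+2$ is the theorem of \cite{GS} quoted above.

\paragraph{Existence.}
If $p<-1$, a multiple of $x_N^{2/(1-p)}$ is a solution. For $p>1$ put
$$\alpha=\frac2{p-1},\qquad k=2\alpha+2,\qquad m=\lfloor k\rfloor,\qquad\varepsilon=k-m\in[0,1).$$
The condition $(N-2)p>N+2$ means $N\ge m+1$, and the range of $p$ in Theorem \ref{Cone} means $N=m+1$.
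A solution in $\R^{m+1}_+$ gives one in $\R^N_+$, $N>m+1$, by adding dummy variables.
So Theorem \ref{Main} follows from Theorem \ref{Cone}, with $p_0=\frac{N_0+1}{N_0-3}$.

From now on $N=m+1$, and $m$ exceeds a sufficiently large absolute constant.
We write $x=(s,y)\in\R\times\R^m$ and $r=|y|$. Let $K(x)=c_N|x|^{1-m}$ be the Newton kernel and $Kf=K*f$.
The elementary inequality $K(x)K(x')\le C K(x+x')(K(x)+K(x'))$ gives
\begin{equation}\label{3G}
K(q\,Kf)\le C_N\|Kq\|_\infty\,Kf\qquad\mbox{for }\:q,f\ge0 .
\end{equation}

\paragraph{\it Filaments.}
Let $W=W(s,r)$ be a solution of $-\Delta W=W^p$ in $\R^N$ which is even and $P$--periodic in $s$
and lies between two positive multiples of $(1+r)^{2-m}$. Set
$$V=pW^{p-1},\qquad L=-\Delta-V,\qquad\Sigma=\{0<s<P/2\},\qquad
Q(\phi)=\int_\Sigma\big(|\nabla\phi|^2-V|\phi|^2\big)dx .$$
Note that $W^p=O(r^{-m-1})$, $V=O(r^{-3})$ and $W=KW^p$. We call $W$ a {\em filament} if
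\begin{itemize}
\item[(F1)] $W_r\le0$ everywhere and $W_s\le0$ in $\Sigma$;
\item[(F2)] $Q\ge0$ on $C_0^\infty(\Sigma)$;
\item[(F3)] for some $r_0>0$, the function $r^\alpha W(0,r)$ is nondecreasing on $(0,r_0)$ and nonincreasing on $(r_0,\infty)$.
\end{itemize}
This class is invariant under the scaling $W\mapsto\lambda^\alpha W(\lambda\,\cdot)$.
By the strong maximum principle, $-W_{y_1}$ is a positive solution of $L\phi=0$ in $\{y_1>0\}$. We put
$$g(r)=W(0,r),\qquad\gamma=\frac{rW_{ss}(0,r)}{g'(r)},\qquad
\hat W=\Big(\frac r\alpha\Big)^{\alpha}W,\qquad z(t)=\log\hat W(0,e^t),$$
and $\V=\frac{(m-1)(m-3)}{4r^2}-V$. On functions radial in $y$, the substitution $\psi=r^{(m-1)/2}\phi$
turns $L$ into $-\partial_s^2-\partial_r^2+\V$.

\begin{lemma}\label{L-shape}
There are absolute constants $\Lambda,C,C_0,c>0$ such that every filament with $r_0=1$ has the following properties.
\begin{itemize}
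\item[$i)$] $0\le\gamma\le1$ and $g(\sqrt{r^2+s^2})\le W(s,r)\le g(r)$.
\item[$ii)$] $z\le C$, and $I=\{z\ge-\Lambda\}$ is an interval of length at most $C/\sqrt\alpha$ containing $0$.
Moreover, $\ddot z\le-c\alpha$ on $I$ and $|\dot z|\ge\sqrt\alpha$ outside $I$.
\item[$iii)$] $\V\ge-C\alpha/r^2$ everywhere, and $\V>0$ unless $|r-1|+\dist(s,P\Z)\le C/\sqrt\alpha$.
\item[$iv)$] Fix a spherical harmonic $Y$. A subspace of $H^1(\Sigma)$ which consists of functions $\phi(s,r)Y(y/r)$,
and on which $Q\le0$, has dimension at most $C_0$.
\end{itemize}
\end{lemma}

\proof
$(i)$ The function $\phi=y_1W_s-sW_{y_1}$ solves $L\phi=0$ and is nonnegative on the boundary of
$\Sigma\cap\{y_1>0\}$. Extend its negative part in this set by zero to $\{y_1>0\}$.
The form of $L$ is nonnegative in $\{y_1>0\}$ and vanishes on this extension.
So the extension solves $L\phi=0$ there, and since it vanishes on an open set, it is zero.
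Thus $rW_s-sW_r\ge0$ in $\Sigma$. Together with (F1) this gives $(i)$.

$(ii)$ On the hyperplane $s=0$ the equation reads
\begin{equation}\label{ODE}
g''+\frac{m-1+\gamma}{r}\,g'+g^p=0 .
\end{equation}
Hence $g(|x|)$ is superharmonic in $\R^{m+1}$, so $0\le-rg'/g\le m-1$ and $|\dot z|\le\alpha+1$. In terms of $z$,
$$\ddot z+\dot z^2=\alpha(\alpha-\varepsilon)+\Gamma-\alpha^2e^{2z/\alpha},\qquad
\Gamma:=\gamma\alpha+(\varepsilon-\gamma)\dot z=O(\alpha).$$
Write $\ol f(t)=e^{-2z(t)}\int_{\pm\infty}^tf\,d(e^{2z})$, starting from $+\infty$ if $t\ge0$ and from $-\infty$ if $t<0$.
By (F3) this is an average of $f$ with respect to a probability measure. Integrating the equation against $d(e^{2z})$ we get
\begin{equation}\label{first}
\dot z^2=\alpha(\alpha-\varepsilon)+\ol\Gamma-\frac{\alpha^3}{\alpha+1}e^{2z/\alpha},\qquad
-\ddot z=\frac{\alpha^2}{\alpha+1}e^{2z/\alpha}+\ol\Gamma-\Gamma .
\end{equation}
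The first identity gives $z\le C$ and $\dot z^2=\alpha^2(1-e^{2z/\alpha})+O(\alpha)$. Therefore
$\dot z^2\le C\alpha(1+|z|)$, and we can fix an absolute $\Lambda\ge5$ such that $\dot z^2\ge\alpha$ where $z\le-\Lambda$.
In particular $0\in I$. Where $z\ge-\Lambda-1$, both $|\dot z|$ and its average are $O(\sqrt\alpha)$, so that
\begin{equation}\label{second}
-\ddot z/\alpha=1+\ol\gamma-\gamma+O(\alpha^{-1/2}).
\end{equation}

We claim that $|\dot\gamma|\le C\sqrt\alpha$ at every such point. By scaling, move the point for a moment to $r=1$.
Put $s=\sigma/\sqrt\alpha$, $r=1+\tau/\sqrt\alpha$ with $|\tau|\le\sqrt\alpha/2$, and
$\tilde W=r^{(1-\varepsilon)/2}\hat W=\alpha^{-\alpha}r^{(m-1)/2}W$. Then
\begin{equation}\label{tilde}
\tilde W_{\sigma\sigma}+\tilde W_{\tau\tau}=q\tilde W,\qquad
q=\frac1{r^2}\Big(\frac{(m-1)(m-3)}{4\alpha}-\alpha\hat W^{2/\alpha}\Big).
\end{equation}
Here $\tilde W\le C$ and $|q|\le C(1+|\log\tilde W|)$, so $|\nabla\tilde W|\le C$ for $|\tau|\le\sqrt\alpha/3$.
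By $(i)$ and the bound on $\dot z$, the function $\tilde W$ is bounded away from zero on bounded sets of the
$(\sigma,\tau)$--plane, uniformly in $m$. It is therefore uniformly bounded in $C^3$ on such sets.
Since $\gamma=-\frac{\alpha r^2}{\alpha-\dot z}\tilde W_{\sigma\sigma}/\tilde W$ at $\sigma=0$, the claim follows.

Next we show that $1+\ol\gamma-\gamma\ge c$ at any $t_1\in I$. Let $t_1\ge0$; the other case is symmetric.
We may assume that $\gamma(t_1)>\frac12$. Let $t_2>t_1$ be the first point at which either $z=z(t_1)-1$ or $\gamma=\frac14$.
In the second case $\gamma\le\frac12$ on an interval $[t_2-c/\sqrt\alpha,t_2]\subset[t_1,t_2]$.
There $\dot z\le0$, and $\ddot z\le-\alpha/4$ by (\ref{second}).
So in both cases $z(t_1)-z(t_2)\ge c'$ with an absolute $c'>0$, while $\gamma\ge\frac14$ on $[t_1,t_2]$.
Hence $\ol\gamma(t_1)\ge\frac14(1-e^{-2c'})$.
Now (\ref{second}) gives $\ddot z\le-c\alpha$ on $I$. The bound on the length of $I$ follows, as $|\dot z|\le C\sqrt\alpha$ there.

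$(iii)$ We have $r^2V=(\alpha^2+2\alpha)\hat W^{2/\alpha}$ and $(m-1)(m-3)/4\ge\alpha^2-\alpha-1$.
So $r^2\V\ge-C\alpha$, and $\V>0$ where $\hat W\le e^{-\Lambda}$.
Suppose that $\hat W>e^{-\Lambda}$ at a point $(\sigma_1,\tau_1)$ of $\ol\Sigma$. Then $|\tau_1|\le C$ by $(ii)$.
By (F1) and the gradient bound, $\tilde W\ge c$ for $0\le\sigma\le\sigma_1$, $|\tau-\tau_1|\le c$.
Let $l$ be a large absolute constant and suppose that $\sigma_1\ge l$. For a standard cut--off function $\zeta$ of the rectangle
$(0,l)\times(\tau_1-l,\tau_1+l)$, the inequality $Q(\zeta W)\ge0$ becomes
$$0\le\iint\tilde W^2\big(|\nabla\zeta|^2-2r^{-2}\hat W^{2/\alpha}\zeta^2\big)\,d\sigma d\tau\le C-cl .$$
This is false, so $\sigma_1<l$.

$(iv)$ Up to a positive factor, $Q(\phi Y)\ge\iint(|\psi_s|^2+|\psi_r|^2+\V|\psi|^2)\,dsdr$ with $\psi=r^{(m-1)/2}\phi$.
By $(iii)$, $\V$ is positive outside a rectangle with sides at most $C/\sqrt\alpha$, and $\V\ge-C\alpha$ in it.
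The number of Neumann eigenvalues of this rectangle not exceeding $C\alpha$ is bounded by an absolute constant $C_0$.
If $\psi\ne0$ is orthogonal on the rectangle to the corresponding eigenfunctions, then $Q(\phi Y)>0$.
\qed

\begin{lemma}\label{L-exist}
For every $k\in[m,m+1)$ there exists a filament.
\end{lemma}

\proof
We fix $m$ and treat $k$, and with it $p=\frac{k+2}{k-2}$, as an unknown. Use the variable $\theta=\omega s$, where $\omega=2\pi/P$.
We work with continuous functions of $(\theta,r)$, even and $2\pi$--periodic in $\theta$, normed by $\sup(1+r)^{m-2}|\cdot|$.
The operator $K_\omega=(-\Delta_y-\omega^2\partial_\theta^2)^{-1}$ maps functions of size $O((1+r)^{-m-1})$ compactly into this space.
Denote by $\langle f\rangle$ the mean of $f$ in $\theta$, and let $f^\perp=f-\langle f\rangle$.
We seek $W=U(r)+\delta\psi$, with $\delta\ge0$ and $\langle\psi\rangle=0$, from the system
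$$U=K_\omega\langle W^p\rangle,\qquad
\psi=K_\omega\Big(\psi\int_0^1p(U+t\delta\psi)^{p-1}dt\Big)^\perp,\qquad
W(0,0)=1,\qquad\psi(0,0)-\psi(\pi,0)=2 .$$
The unknowns $(U,\psi,k,\omega)$ are subject to the open conditions $\inf(1+r)^{m-2}W>0$, $|k-m|<1$, $\omega>0$.
The system is a compact perturbation of the identity. For any solution, $-\Delta W=W^p$ and $L\psi_s=0$.
Testing with $W$ and $y\cdot\nabla_yW$ gives $\int_\Sigma W_s^2=(1-\frac mk)\int_\Sigma|\nabla W|^2$.
So $k\ge m$, with equality when $\delta=0$.

Let $\mathcal A$ be the set of solutions which satisfy $W_r\le0$, $\psi_s\le0$ in $\Sigma$, and (F3).
For these, $\psi_s<0$ in $\Sigma$. Hence (F2) holds and $W$ is a filament.
The set $\mathcal A$ is closed in the set of all solutions. It is also open there. Indeed, for a nearby solution the
positive parts of $\psi_s$ in $\Sigma$ and of $W_{y_1}$ in $\Sigma\cap\{y_1>0\}$ satisfy $Q=0$. They vanish outside the union of
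$\{r\ge R\}$, with $R$ large, and a set of small measure. By the inequalities of Hardy and Sobolev they are zero.
Condition (F3) persists by Lemma \ref{L-shape}$(ii)$, because $rg'/g$ tends to $0$ as $r\to0$ and to $2-m$ as $r\to\infty$,
uniformly for nearby solutions.

If $\delta=0$, then $U$ is the Aubin--Talenti function in $\R^m$ with $U(0)=1$. It is well known that
$-\Delta_y-pU^{p-1}$ has a single negative eigenvalue $-\omega_0^2$, with a positive radial eigenfunction $Z$, $Z(0)=1$,
and that its radial decaying kernel is spanned by $U_0=\alpha U+rU'$.
So $\mathcal A$ has exactly one point with $\delta=0$, given by $\psi=Z\cos\theta$ and $\omega=\omega_0$.
At this point the linearized system is triangular. Its $(U,k)$ block is invertible since $U_0(0)\ne0$ and
$\int U_0U^p\log U=\frac\alpha{p+1}\int U^{p+1}\ne0$. Its $(\psi,\omega)$ block is invertible since $-\omega_0^2$ is simple.
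The component $\mathcal C$ of the solution set through this point lies in $\mathcal A$ and cannot return to $\delta=0$.
By the Leray--Schauder continuation principle, $\mathcal C$ is not compact.
It remains to prove that $\mathcal A\cap\{k\le k_1\}$ is compact for each $k_1<m+1$, for then $k$ takes all values in $[m,m+1)$ on $\mathcal C$.

On this set $W\le1$, and $g\ge\frac12$ for $r\le1$ by (\ref{ODE}). By Lemma \ref{L-shape}$(ii)$, $r_0$ is bounded and
$W\le g\le C(1+r)^{-\alpha-1}$, with constants now depending on $m$. Thus $W^{p-1}\le Cr^{-2-2/\alpha}$.
Comparison with $r^{2-m}(1-r^{-1/\alpha})$ for large $r$ gives $W\le C(1+r)^{2-m}$. Also $\omega^2\le\sup V=p$, because $Q(\psi_s)=0$.

Suppose that $\omega\to0$ along a sequence. A subsequence converges locally to a solution $W$ with $W(0,0)=1$ which is
nonincreasing in $s$ and stable in $\{s>0\}$. Its limit as $s\to\infty$ is a stable fast decaying solution in $\R^m$.
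Testing the stability inequality with this limit shows that it is zero. Hence the quantity
$$\int_{\R^m}\Big(\frac12|\nabla_yW|^2-\frac12W_s^2-\frac{W^{p+1}}{p+1}\Big)dy,$$
which does not depend on $s$, vanishes. Multiplying (\ref{ODE}) by $r^mg'$ we see that at $s=0$ it equals
$\frac1m\int_{\R^m}(1-\gamma)g'^2dy$. So $\gamma\equiv1$, and $g=O(r^{2-m})$ is a positive radial solution in $\R^{m+1}$.
As $k<m+1$, this contradicts Pohozaev's identity.

Thus $\omega\ge c$. It follows that $W=KW^p\ge c(1+r)^{2-m}$ and that $W$ ranges over a precompact set. Clearly $\delta\le\frac12$.
Finally, $\psi$ is bounded. Otherwise a subsequence of $\psi/\|\psi\|$ would converge to some $\psi^*\ne0$ of mean zero with
$L\psi^*_s=0$, $\psi^*_s\le0$ in $\Sigma$ and $\psi^*(0,0)=\psi^*(\pi,0)$, contrary to the strong maximum principle.
\qed

\paragraph{\it The linearized equation.}
Let $W$ be a filament and $(\Sh\phi)(s,y)=\phi(s+P,y)$. A {\em Bloch solution} with frequency $\xi\in\R/2\pi\Z$
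is a complex solution of $L\Psi=0$ with $\Sh\Psi=e^{i\xi}\Psi$ and $|\Psi|\le CW$. It satisfies $\Psi=K(V\Psi)$.
We fix the absolute constant
$$J=4C_0+2,$$
where $C_0$ is taken to be an integer, and we assume that $\alpha>2J$. The next lemma takes the place of nondegeneracy.

\begin{lemma}\label{L-Jordan}
Let $L\phi=0$ and $|\phi|\le C(1+|s|+r)^JW$. If $(\Sh-e^{i\xi})^{J+1}\phi=0$ for a real $\xi$, then $(\Sh-e^{i\xi})^{J}\phi=0$.
\end{lemma}

\proof
Suppose not. After a projection we may assume that $\phi$ involves a single spherical harmonic.
The operator $A=\Sh+\Sh^{-1}-2\cos\xi=\Sh^{-1}(\Sh-e^{i\xi})(\Sh-e^{-i\xi})$ commutes with the reflection $s\mapsto-s$.
The least $l$ with $A^l\phi=0$ satisfies $l\ge(J+1)/2$, so $l\ge2C_0+2$.
Replace $\phi$ by its even or its odd part, whichever has the same $l$.

All functions $A^a\phi$ belong to $H^1(\Sigma)$, since $m>2J+4$. For two solutions with this decay the Wronskian
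$[\phi_1,\phi_2]=\int_{\R^m}(\partial_s\phi_1\,\ol\phi_2-\phi_1\,\partial_s\ol\phi_2)\,dy$ does not depend on $s$.
If both are even or both are odd, then integration by parts gives
$$Q(\phi_1,\phi_2)=\int_{s=P/2}\partial_s\phi_1\,\ol\phi_2\,dy=\int_{s=P/2}\phi_1\,\partial_s\ol\phi_2\,dy
=\pm\frac12[\phi_1,\Sh^{-1}\phi_2].$$
As $\Sh$ preserves the Wronskian, $Q(A\phi_1,\phi_2)=Q(\phi_1,A\phi_2)$.
Hence $Q$ vanishes on the span of the functions $A^a\phi$, $l/2\le a<l$.
There are at least $C_0+1$ of them. They are linearly independent, and by unique continuation so are their restrictions to $\Sigma$.
This contradicts Lemma \ref{L-shape}$(iv)$.
\qed

\medskip
For $i=1,2$ let $y^{(i)}$ denote $y$ with the coordinate $y_i$ deleted. An {\em $i$--ridge} is a smooth function of $(s,y^{(i)})$
which vanishes for large $|y^{(i)}|$. We write $(f,\Psi)=\int_{0<s<P}f\,\ol\Psi\,dx$.

\begin{lemma}\label{L-ridge}
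Let $\mathcal N$ be a finite--dimensional space of Bloch solutions with frequency $\xi$.
\begin{itemize}
\item[$i)$] Every antilinear functional on $\mathcal N$ has the form $(\mu^1+\mu^2,\cdot\,)$, where $\mu^i$ is an $i$--ridge with $\Sh\mu^i=e^{i\xi}\mu^i$.
\item[$ii)$] Let $\xi=0$, $i\in\{1,2\}$ and $R>0$. There is a periodic $i$--ridge $\mu\ge0$ with $\mu\ge1$ for $|y^{(i)}|\le R$
and $(\mu,\Psi)=0$ for all $\Psi\in\mathcal N$.
\end{itemize}
\end{lemma}

\proof
Because of the positive solution $-W_{y_1}$, the form $Q$ is nonnegative on spherical harmonics of degree one, and hence positive on those of higher degree.
Every Bloch solution is therefore of the form $\Psi_0(s,r)+\sum_l y_l\Psi_l(s,r)$. Let $\X_i\Psi=\int_\R\Psi\,dy_i$.
On radial functions this is the Abel transform, which is injective. Since
$\X_i\Psi=\X_i\Psi_0+\sum_{l\ne i}y_l\X_i\Psi_l$, the equalities $\X_1\Psi=\X_2\Psi=0$ force $\Psi=0$. This proves $(i)$.

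For $(ii)$ we use ridges depending on $(s,|y^{(i)}|)$ only, and these see only the radial part of $\Psi$.
By the separation theorem it suffices to show that {\em no real, radial, periodic Bloch solution $\Psi\ne0$ has $\X_i\Psi\ge0$.}
Indeed, the nonnegative ridges then represent all real functionals on any finite--dimensional space of such solutions,
and we can add one of them to a given nonnegative ridge so as to cancel its functional.

Suppose that such solutions $\Psi$ exist for a sequence of filaments with $r_0=1$ and $m\to\infty$.
Normalize $\psi=r^{(m-1)/2}\Psi$ by $\max|\psi|=1$. At a maximum point of $|\psi|$ we have $\V\le0$.
By Lemma \ref{L-shape}$(iii)$ we can choose this point in a fixed bounded set of the $(\sigma,\tau)$--plane.
Note that $\V/\alpha=q-2r^{-2}\hat W^{2/\alpha}$, with $q$ as in (\ref{tilde}).
Along a subsequence we obtain bounded limits $\psi\not\equiv0$ and $\tilde W>0$ on $\R^2$ such that
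$$\Delta\tilde W=q\tilde W,\qquad\Delta\psi=(q-2)\psi .$$
Before passing to the limit, the inequality $\X_i\Psi\ge0$ reads
$$\int_\R(1+t^2/\alpha)^{-(m-1)/4}\,\psi\big(s,r\sqrt{1+t^2/\alpha}\,\big)\,dt\ge0 .$$
The weight tends to $e^{-t^2/2}$, and the displacement in $\tau$ is $O(t^2/\sqrt\alpha)$. So the limit $\psi$ is nonnegative, and hence positive.
Then $-\Delta+q-2\ge0$, that is, $\iint\tilde W^2(|\nabla\zeta|^2-2\zeta^2)\ge0$ for all $\zeta\in H^1(\R^2)$.
This fails for $\zeta=\exp(-\sqrt{\sigma^2+\tau^2})$.
\qed

\medskip
From now on $m$, $p$ and a filament $W$ with $P=1$ are fixed, and constants may depend on them.
Choose $\rho_0$ so large that $C_N\|K(V1_{r>\rho_0})\|_\infty\le\frac12$. By (\ref{3G}), the Neumann series gives a symmetric Green operator $K'$
of $-\Delta-V1_{r>\rho_0}$ with kernel between $K$ and $2K$. Put $V_0=V1_{r\le\rho_0}$ and $T=1-V_0K'$, acting on $L^\infty(\{r\le\rho_0\})$. Then
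\begin{equation}\label{reduce}
Tf=V_0K'h\qquad\mbox{implies}\qquad L\,K'(h+f)=h .
\end{equation}
We identify a function with the sequence of its restrictions to the cells $\{j\le s<j+1\}$.
A {\em convolution} is an operator $\sum_jB_j\Sh^j$ on such sequences with $\sum\|B_j\|<\infty$. Its {\em symbol} is $\sum B_je^{ij\xi}$.
Every operator--valued $C^2$ function of $\xi$ is a symbol.

\begin{lemma}\label{L-linear}
Nonzero Bloch solutions exist for only finitely many frequencies $\xi_a$, and for each $a$ the Bloch solutions form a space with a finite basis $(\Psi_{a,l})_l$.
There are convolutions $\F_a$, with values in sequences of vectors, such that
\begin{itemize}
\item[$i)$] the symbol of $\F_a$ at $\xi_a$ is $v\mapsto((v,\Psi_{a,l}))_l$;
\item[$ii)$] if $v$ is bounded and $\F_av=(\Sh-e^{i\xi_a})^Jz_a$ for all $a$, with bounded $z_a$, then $Tf=v$ has a solution which depends linearly on $(v,(z_a))$ and satisfies
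$\|f\|_\infty\le C(\|v\|_\infty+\sum_a\|z_a\|_\infty)$.
\end{itemize}
\end{lemma}

\proof
The operator $T$ is a convolution with coefficients of size $O(|j|^{1-m})$. Its symbol $T(\xi)$ is of class $C^{m-3}$, and $1-T(\xi)$ is compact.
The map $f\mapsto K'f$ identifies $\ker T(\xi)$ with the Bloch solutions. Since $K'$ is symmetric, the range of $T(\xi)$ is their annihilator.

Suppose that $T(\xi_a)$ has a kernel of dimension $n_a>0$. Choose $R_+$, with values in ${\mathbb C}^{n_a}$, bijective on this kernel, and
$R_-$ with $(R_-c,\Psi_{a,l})=c_l$. For $\xi$ near $\xi_a$ we can write
$$\begin{pmatrix}T(\xi)&R_-\\ R_+&0\end{pmatrix}^{-1}=\begin{pmatrix}B(\xi)&E(\xi)\\ F(\xi)&-M(\xi)\end{pmatrix},
\qquad\mbox{so that}\qquad TB+R_-F=1,\quad TE=R_-M .$$
Here $F(\xi_a)$ is the map in $(i)$, and $E$ is injective.

There is no polynomial vector $c(\xi)$ with $c(\xi_a)\ne0$ and $Mc=O(|\xi-\xi_a|^{J+1})$. For otherwise the sequence
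$f_j=\partial_\xi^J(e^{ij\xi}E(\xi)c(\xi))|_{\xi=\xi_a}$ would satisfy $Tf=0$, and $\phi=K'f$ would contradict Lemma \ref{L-Jordan}.
Among polynomial matrices $C(\xi)$ invertible at $\xi_a$, choose one which maximizes the sum of the orders $J_l\le J$
to which the columns of $MC$ vanish at $\xi_a$. The leading coefficients of these columns are independent, since otherwise
a column operation would raise one of the orders. Hence $MC=\tilde M\,{\rm diag}((\xi-\xi_a)^{J_l})$ with $\tilde M\in C^2$ invertible at $\xi_a$.
It follows that $\xi_a$ is isolated and that $M_a(\xi)=(e^{i\xi}-e^{i\xi_a})^JM(\xi)^{-1}$ is of class $C^2$ near $\xi_a$.

Let $\zeta_a$ be a cut--off function equal to $1$ near $\xi_a$, with small support. Let $\F_a$ have a $C^2$ symbol equal to $F$ on that support.
Identifying convolutions with their symbols, we obtain a solution from the formula
$$f=\Big(1-\sum_a\zeta_a\Big)T^{-1}v+\sum_a\zeta_a\big(Bv+EM_az_a\big).$$
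\qed

\paragraph{\it A filament in an external field.}
We now compensate an arbitrary small field $\beta$ by two almost superharmonic ridges which vanish on long stretches of the filament.

\begin{lemma}\label{L-field}
Let $C_1>0$, let $n$ be a large integer, and let $0<\eta\le C_1n^{-\alpha}$, $\rho=n^{1/m}$, $D=n^{3/(m-1)}$.
To each continuous $\beta$ on $\{r\le\rho\}$ with $|\beta|\le\eta$ one can assign a function $F$ and $i$--ridges $\chi^i$, $i=1,2$, such that
\begin{equation}\label{F}
F=\big(KF+1_{r\le\rho}(\beta+\chi^1+\chi^2)\big)^p,\qquad F=(1+o(1))W^p\quad\mbox{uniformly as }\:n\to\infty,
\end{equation}
\begin{equation}\label{chi}
0\le\chi^i\le C\eta,\qquad\Delta\chi^i\le C\eta n^{-3},\qquad
{\rm supp}\,\chi^i\subset\{|y^{(i)}|\le2D,\ \dist(s,n\Z)\ge n/5\}.
\end{equation}
The assignment commutes with $\Sh^n$. It is bounded and continuous from the sup norm of $\beta$ to the sup norms of $F/W^p$ and of each derivative of $\chi^i$.
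\end{lemma}

\proof
By Lemma \ref{L-ridge}$(i)$ there are sums of two ridges $\mu_a[c]$, with frequency $\xi_a$ and linear in $c\in{\mathbb C}^{n_a}$, such that $(\mu_a[c],\Psi_{a,l})=c_l$.
Let $\mu_*$ be the sum of the two ridges of Lemma \ref{L-ridge}$(ii)$, for the space of all periodic Bloch solutions and for an $R$ which exceeds the widths of the ridges in all the $\mu_a[c]$.
Fix $0\le\vartheta\in C_0^\infty(\frac14,\frac34)$, $\vartheta\not\equiv0$. On the block $bn\le s<(b+1)n$, $b\in\Z$, put $t=s/n-b$ and
$$\mu=\vartheta(t)\Big(C_2\eta\,\mu_*+\sum_a\mu_a[c_{a,b}(t)]\Big)(s-bn,y),$$
where the $c_{a,b}$ are vector polynomials of degree less than $J$. Let $\|c\|$ be the supremum of their coefficients.
Let $\varphi_D\ge0$ be the standard radial mollifier of radius $D$ in $\R^N$, and set $\chi=(K-K*\varphi_D)*\mu$.
The kernel here is nonnegative, is at most $K$, and is supported in the ball of radius $D$.
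The splitting $\mu=\mu^1+\mu^2$ into ridges gives $\chi=\chi^1+\chi^2$, and $|\chi^i|\le C(C_2\eta+\|c\|)$.

Given $h$ with $|h|\le\eta W^p$, we first solve the linear equation
\begin{equation}\label{lin}
L\phi=h+1_{r\le\rho}V(\beta+\chi).
\end{equation}
Let $v=V_0K'(h+1_{r\le\rho}V(\beta+\chi))$. We choose $c$ so that
\begin{equation}\label{moments}
\frac1n\sum_{j=0}^{n-1}\Big(\frac jn\Big)^le^{-ij\xi_a}(\F_av)_{bn+j}=0\qquad\mbox{for all }\:a,\ b\ \mbox{ and }\:0\le l<J .
\end{equation}
Since $KV$ is bounded, $h$ and $\beta$ contribute $O(\eta)$ to these sums.
The map $\mu\mapsto\F_av$ is composed of operators with uniformly integrable tails on the functions concerned.
So, in computing the contribution of $\mu$ to $(\F_av)_{bn+j}$, we may freeze $t=j/n$ and replace $\rho$ and $D$ by $\infty$.
The error is $o(1)(C_2\eta+\|c\|)$ as $n\to\infty$, uniformly in $b$ and $j$.
The parts of $\mu$ with frequency different from $\xi_a$ then produce oscillating sums in (\ref{moments}), of size $O(1/n)(C_2\eta+\|c\|)$.
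For a part $\mu'$ with frequency $\xi_a$ we use
$$(V_0K'(VK\mu'),\Psi_{a,l})=(VK\mu',\Psi_{a,l})=(\mu',\Psi_{a,l}).$$
Thus $\mu$ contributes $\int_0^1t^l\vartheta(t)c_{a,b}(t)\,dt+o(1)(C_2\eta+\|c\|)$ to (\ref{moments}).
The moment matrix of $\vartheta$ is invertible. Hence (\ref{moments}) has a unique bounded solution $c$, affine in $(h,\beta)$, and
$\|c\|\le C\eta+o(1)C_2\eta$ with $C$ independent of $C_2$. Fix $C_2$ so large that ${\rm Re}\,\mu^i\ge0$ for large $n$.

By (\ref{moments}), summing $J$ times in each block gives $\F_av=(\Sh-e^{i\xi_a})^Jz_a$ with $|z_a|\le Cn^J\eta$.
Lemma \ref{L-linear} and (\ref{reduce}) now give a solution of (\ref{lin}). We replace $\phi$, $\mu$ and $\chi$ by their real parts.
Since $1_{r\le\rho}\le CnW$ and $K'W^p\le2W$, the function $\Xi=\phi+1_{r\le\rho}(\beta+\chi)$ satisfies $|\Xi|\le Cn^J\eta W$.
In the same way, the map $h/W^p\mapsto\Xi/W$ has Lipschitz constant at most $Cn^J$ in the sup norm.

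Now $n^{2J}\eta\to0$, because $\alpha>2J$. Therefore $h\mapsto(W+\Xi)^p-W^p-V\Xi$ is a contraction of $\{|h|\le\eta W^p\}$ into itself.
At its fixed point $F=(W+\Xi)^p$ satisfies $KF=W+\phi$, which is (\ref{F}).
Finally, $\Delta\chi^i=\varphi_D*\mu^i-\mu^i\le C\eta D^{1-m}=C\eta n^{-3}$. The other assertions are clear from the construction.
\qed

\paragraph{\it Existence -- completed.}
After a similarity we may assume that $G$ contains all points within distance $2$ of $\Pi=\R^4\times[0,1]^{N-4}$.
Let $\G$ be the Green operator of $G$; its kernel is at most $K$. We denote by $B_R$ the ball $\{|x|<R\}$.

\medskip\noindent{\it Step 1. A tree of tori.}
Choose unit vectors $e_j,e_j'$, $j\ge1$, so that for each $j$ the vectors $e_j,e_j',e_{2j},e_{2j+1}$ form an orthonormal basis of $\R^4\times\{0\}$.
Tile $\Pi\cap e_j^\perp$ by unit cubes with edges parallel to $e_j'$, $e_{2j}$, $e_{2j+1}$ and the last $N-4$ axes.
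We shall choose a finite union $S_j$ of these cubes, disjoint from $B_j$, and a radius $R_j\ge4\sup_{S_j}|x|$.
Rotating $S_j$ in the plane of $e_j,e_j'$ about the point $R_je_j'$, we obtain a set $T_j\subset\Pi\setminus B_j$.
Let $\varphi\in[-\pi,\pi]$ be the angle of rotation and $\pi_j:T_j\to S_j$ the projection along the circles.
The set $S_1$ is a single cube. For $i=2j,2j+1$, the set $S_i$ consists of the cubes which are disjoint from $B_i$ and
come within distance $1$ of the orthogonal projection of $T_j$ to $e_i^\perp$.

Put $H_i=K1_{T_i}$. For $i=2j,2j+1$ the set $T_i$ lies within distance $C(S_j)$ of a surface $\mathcal T$ which is uniformly bi--Lipschitz to a product of two circles.
The part of $\mathcal T$ in any ball of radius $a$ is covered by $C(a/a')^2$ balls of radius $a'\le a$. Hence
$$H_i\le C(S_j)(1+\dist(x,\mathcal T))^{4-N},\qquad\int_{|x-x_0|<a}(1+\dist(x,\mathcal T))^{-3}dx\le Ca^N(1+a)^{-3}.$$
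Since $(p-1)(N-4)\ge3$, both $\|H_i\|_\infty$ and $\|KH_i^{p-1}\|_\infty$ are bounded in terms of $S_j$ alone, whatever $R_j$ and $R_i$ are.
For $i=1$ they are bounded independently of $R_1$.
So we can fix $\epsilon_1>0$ at the start, and $\epsilon_{2j}=\epsilon_{2j+1}>0$ as soon as $S_j$ is known, in such a way that
$$\sum_j\epsilon_j\|H_j\|_\infty\le1,\qquad C_N\sum_j\epsilon_j^{p-1}\|KH_j^{p-1}\|_\infty\le\frac1{16}.$$
The function $H=\sum\epsilon_jH_j$ is continuous and tends to zero at infinity. By (\ref{3G}), and since $p\le2$,
\begin{equation}\label{H}
K\big((4H)^p\big)\le H .
\end{equation}
At stage $j$ the data $S_j$ and $\epsilon_j$ are known. We choose, in this order, $\epsilon_{2j}=\epsilon_{2j+1}$, a small number $d=d_j$ with $1/d$ an integer, and a large $R_j$.
Below, $o(1)$ refers to the iterated limit in which first $R_j\to\infty$ and then $d\to0$. Constants may depend on the earlier stages.

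\medskip\noindent{\it Step 2. The $j$-th bundle of filaments.}
Let $\mathcal B=\{w\in C(G):|w|\le4H\}$, with the topology of locally uniform convergence. For $w\in\mathcal B$ put $u_0=w$ and $\chi_1=0$.
At stage $j$ we are given a continuous function $u_{j-1}$ and a function
$$0\le\chi_j\in C_0^\infty({\rm int}\,S_j),\qquad\Delta\chi_j\le\epsilon_j/2,$$
both depending continuously on $w$. The bounds for $|u_{j-1}|$, for the derivatives of $\chi_j$ and for the distance from its support to $\partial S_j$
will not depend on $w$ or on the parameters not yet chosen.

First we bend $\chi_j$ along $T_j$. Fix $\Theta\in C_0^\infty(-1,1)$ with $0\le\Theta\le1$ and $\Theta=1$ near $0$.
For $j\ge2$ fix $\zeta_j\in C_0^\infty(\R^N)$ with $0\le\zeta_j\le1$ and $\zeta_j=1$ on $T_{\lfloor j/2\rfloor}$.
Extend $\chi_j$ to be constant in the direction $e_j$, and put $\tilde\chi_1=0$ and
$$\tilde\chi_j=\zeta_j\chi_j+(1-\zeta_j)\,\Theta(\varphi)\,\chi_j\circ\pi_j .$$
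For large $R_j$ this function is supported in $T_j$, and
\begin{equation}\label{bend}
\Delta\tilde\chi_j=\Theta(\varphi)(\Delta\chi_j)\circ\pi_j+o(1)\quad\mbox{uniformly.}
\end{equation}

Divide $S_j$ into cubes of side $d$, indexed by $\nu$. In the middle half of each cube choose a point $a_\nu$, so that the projections of
these points along $e_{2j}$ are at least $d^{3/2}$ apart, and likewise along $e_{2j+1}$. The points can be chosen one by one, since the
volume excluded in any cube is at most $Cd^{3(m-1)/2}=o(d^m)$. Let $\Gamma_\nu\subset T_j$ be the circle through $a_\nu$, and let $R_\nu'$ be its radius.

Put $c_W=\int_{0<s<1}W^pdx$. Define a density $\varrho_\nu(\varphi)$, a thickness $\lambda=\lambda_\nu(\varphi)$ and a number $\ell$ by
$$\varrho_\nu=\Theta(\varphi)\big(\epsilon_j-\Delta\chi_j(a_\nu)\big)+(1-\Theta(\varphi))\,t_\nu\epsilon_j,\qquad
c_W\lambda^{m-2-\alpha}=d^m\varrho_\nu,\qquad\ell^{\,m-2-\alpha}=d^m .$$
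Note that $\ell\le d^2$. Let $n=\lceil A/\ell\rceil$, where $A$ is a large constant fixed below.
The numbers $t_\nu\in(0,1]$ serve to close up the filaments. The integral $\int_{-\pi}^\pi R_\nu'\,d\varphi/\lambda$ is continuous and strictly decreasing in $t_\nu$.
It is at most $C_3R_j/\ell$ for $t_\nu=1$, and it is at least $c\,t_\nu^{-1/(m-2-\alpha)}R_j/\ell$.
Fix a multiple $M$ of $n$ between $C_3R_j/\ell$ and $2C_3R_j/\ell$, and choose $t_\nu$ so that the integral equals $M$.
Then $t_\nu$ depends continuously on $\chi_j$, and $c\ell\le\lambda\le C\ell$ with constants independent of $A$.

Define $\varphi(s)$ by $R_\nu'\,d\varphi/ds=\lambda$ and $\varphi(0)=0$. Identify $\R^m$ with $e_j^\perp$ so that the axes $y_1,y_2$ point along $e_{2j},e_{2j+1}$.
Let $\Phi_\nu(s,y)$ be the point $a_\nu+\lambda y$ rotated through the angle $\varphi(s)$. This map is $M$--periodic in $s$ and parametrizes a neighbourhood of $\Gamma_\nu$.
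As $R_j\to\infty$ with $d$ fixed, it approaches a similarity of ratio $\lambda(s_0)$ in $C^2$ on bounded sets of $(s-s_0,y)$, uniformly in $s_0$, and the derivatives of $\lambda$ in $s$ tend to zero.

Apply Lemma \ref{L-field} to $\beta=\lambda^\alpha u_{j-1}\circ\Phi_\nu$ with $\eta=C\ell^\alpha$. We obtain $M$--periodic functions $F_\nu$, $\chi^1_\nu$ and $\chi^2_\nu$.
Let $\kappa_\nu$ be a cut--off function of the distance to $\Gamma_\nu$, equal to $1$ up to distance $d/10$ and to $0$ beyond $d/5$. Put
$$U_\nu=(\lambda^{-\alpha}KF_\nu)\circ\Phi_\nu^{-1},\qquad f_\nu=\kappa_\nu\cdot(\lambda^{-\alpha-2}F_\nu)\circ\Phi_\nu^{-1},$$
$$\chi_{2j}=\sum_\nu(\lambda^{-\alpha}\chi_\nu^1)\circ\Phi_\nu^{-1},\qquad\chi_{2j+1}=\sum_\nu(\lambda^{-\alpha}\chi_\nu^2)\circ\Phi_\nu^{-1},$$
$$u_j=u_{j-1}+\sum_\nu\kappa_\nu U_\nu+\tilde\chi_{2j}+\tilde\chi_{2j+1}.$$
For $i=2j,2j+1$ the function $\chi_i$ is constant in the direction $e_i$. Since $\ell(D+\rho)=o(d^{3/2})$, its summands have disjoint supports,
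and only the $\nu$-th summand meets the {\em core} $\Phi_\nu(\{r\le\rho\})$. By (\ref{chi}) we have $0\le\chi_i\le C$ and $\Delta\chi_i\le C\ell+o(1)\le\epsilon_i/2$.
Moreover $\chi_i$ vanishes in the ball of radius $cA-C$. Fixing $A$ large, we get $\chi_i\in C_0^\infty({\rm int}\,S_i)$ as a function on $e_i^\perp$.
So the induction can continue. By (\ref{F}) and the choice of $\zeta_{2j}$ and $\zeta_{2j+1}$,
\begin{equation}\label{core}
f_\nu=(u_j)_+^p\quad\mbox{in the core,}\qquad f_\nu=\kappa_\nu U_\nu^p\quad\mbox{outside it.}
\end{equation}

\medskip\noindent{\it Step 3. The error.}
Let
$$g_j=\sum_\nu\Delta(\kappa_\nu U_\nu)+\Delta\tilde\chi_j+(u_j)_+^p-(u_{j-1})_+^p .$$
We claim that $d_j$ and $R_j$ can be chosen so that, for all $w\in\mathcal B$ and all later choices,
\begin{equation}\label{error}
|\G g_j|\le2\epsilon_jH_j+\epsilon_{2j}H_{2j}+\epsilon_{2j+1}H_{2j+1}.
\end{equation}
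We use two observations about functions $f$ supported in a set $T_i$. Both follow by cutting $f$ into pieces supported in unit balls.
\begin{itemize}
\item[(a)] If $\sup_x\int_{|x-x'|<1}K(x-x')|f(x')|\,dx'=o(1)$, then $|\G f|\le o(1)H_i$.
\item[(b)] The same conclusion holds if $|f|\le C$ and all translates of $f$ tend to zero weakly, uniformly in the translation.
\end{itemize}
For (b), note that a ball of small radius $a$ about $x$ contributes at most $Ca^2H_i(x)$. Outside this ball the Green kernel is harmonic near $\Pi$,
and its derivatives are bounded by $C(a)K$.

Put $v=u_{j-1}+\tilde\chi_{2j}+\tilde\chi_{2j+1}$, so that $|v|\le C$. Write $g_j=g'+g''+g'''$, where
$$g'=\sum_\nu\big(\Delta(\kappa_\nu U_\nu)+f_\nu\big)+\Delta\tilde\chi_j,\qquad
g''=(u_j)_+^p-v_+^p-\sum_\nu f_\nu,\qquad g'''=v_+^p-(u_{j-1})_+^p .$$
Let $\delta=\dist(x,\Gamma_\nu)$. By (\ref{F}) we have $U_\nu\le Cd^m\delta^{2-m}$ and $|\nabla U_\nu|\le Cd^m\delta^{1-m}$ for $\delta\le d/5$.

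The function $\Delta(\kappa_\nu U_\nu)+f_\nu$ equals $2\nabla\kappa_\nu\cdot\nabla U_\nu+U_\nu\Delta\kappa_\nu$, which is bounded, plus an error due to the curvature of the coordinates.
As $R_j\to\infty$ this error tends to zero in $L^N$, uniformly on unit balls, so it is covered by (a).
Next, $\sum\kappa_\nu U_\nu$ has mean $O(d^2)$ on unit balls, so its Laplacian tends to zero weakly.
The mass of $f_\nu$ per unit length is $(1+o(1))c_W\lambda^{m-2-\alpha}=(1+o(1))d^m\varrho_\nu$.
Let $g^*$ be equal to $\epsilon_j(\Theta+(1-\Theta)t_\nu)$ on the set swept out by the $\nu$-th cube.
By (\ref{bend}) and the definition of $\varrho_\nu$, the difference $g'-g^*$ tends to zero weakly, uniformly under translations.
Since $0\le g^*\le\epsilon_j1_{T_j}$, (a) and (b) give $|\G g'|\le(\epsilon_j+o(1))H_j$.

The function $g''$ is supported in the tubes $\delta\le d/5$. By (\ref{core}) it is bounded in the cores, and $|g''|\le C\min\{U_\nu,U_\nu^{p-1}\}$ outside them.
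Put $\sigma=(p-1)(m-2)\in(3,4]$. In both cases
$$|g''|\le C\ell^{\sigma-2}(\ell\rho+\delta)^{-\sigma}.$$
The potential of this function over one tube is at most $C\rho^{2-\sigma}=o(1)$. Its mean over the tube is at most $C\ell^{\sigma-2}d^{-\sigma}=Cd^{2(p-1)}=o(1)$.
By (a), $|\G g''|\le o(1)H_j$.

Finally, $g'''$ is bounded and vanishes outside the supports of $\tilde\chi_{2j}$ and $\tilde\chi_{2j+1}$.
These meet any unit ball in a set of measure at most $Cd^{-m}(\ell D)^{m-1}\le C\ell^{\alpha-2}=o(1)$, whatever $R_{2j}$ and $R_{2j+1}$ are.
By (a), $|\G g'''|\le o(1)(H_{2j}+H_{2j+1})$. This proves (\ref{error}).

\medskip\noindent{\it Step 4. A fixed point.}
All parameters are now fixed. By (\ref{H}) and (\ref{error}), the map
$$w\mapsto\G(w_+^p)+\sum_{j\ge1}\G g_j$$
sends $\mathcal B$ into itself, and the series converges uniformly. Each term depends continuously on $w$, so the map is continuous.
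Since $T_j\cap B_j=\emptyset$, the sum $\sum g_j$ is locally finite. It is bounded in $L^N_{loc}$ uniformly in $w$, so the image of the map is precompact.
By the Schauder--Tychonoff theorem there is a fixed point $w$. As $G$ is regular, $w$ extends continuously by zero to $\partial G$.

On each bounded set the sequence $u_j$ is eventually constant. Its limit $u$ equals $w$ outside $\Pi$, and the definition of $g_j$ gives
$$-\Delta u=w_+^p+\sum_{j\ge1}\big((u_j)_+^p-(u_{j-1})_+^p\big)=u_+^p\quad\mbox{in }\:G .$$
Hence $u\in C^2(G)\cap C(\ol G)$ and $u=0$ on $\partial G$. All terms added to $w$ are nonnegative, so $u\ge-4H$, and $H$ tends to zero at infinity.
Since $u$ is superharmonic, $u\ge0$. On the circles of the first bundle $u\ge c\ell^{-\alpha}-4$, which is positive for small $d_1$.
By the strong maximum principle $u>0$ in $G$. This proves Theorem \ref{Cone}, and with it Theorem \ref{Main}.
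\qed

\end{document}
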